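\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\bF}{\mathbf F}
\newcommand{\ff}{\mathbf f}
\newcommand{\sU}{\mathsf U}
\newcommand{\vk}{\vec k}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Equivariant Schr\"odinger maps]{Global well-posedness and soliton resolution for equivariant Schr\"odinger maps in two space dimensions}
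\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $m$-equivariant Schr\"odinger maps from $\R^{2+1}$ into $\Sp^2$, with $m\neq0$ and arbitrary finite energy. We prove a dispersive bound which depends only on the energy and holds up to the maximal time of existence, and we deduce soliton resolution. If $|m|\geq2$, every solution is global. For $|m|=2$ this removes the smallness hypothesis from a theorem of Bejenaru, Pillai and Tataru. In that case we also show that the logarithm of the outermost scale is $o(\log t/\log\log t)$, and that the ground state is unstable in the energy space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of Schr\"odinger maps $u:I\times\R^2\to\Sp^2$, that is, solutions of
\begin{equation}\label{SM}
u_t=u\times\Delta u,\qquad u(0)=u_0 .
\end{equation}
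The flow conserves $E(u)=\frac12\int|\nabla u|^2dx$. This quantity is unchanged by the symmetry $u\mapsto u(\lambda^2t,\lambda x)$, so the problem is energy critical. Smooth data have local solutions \cite{SSB,DW,MG}, and small energy data have global, scattering solutions \cite{BIKT1}. We treat data of any size in the equivariant classes.

\subsection{Equivariant maps and solitons}
Let $\vk=(0,0,1)$ and $R=\vk\,\times$. A map is $m$-equivariant if it has the form $u=e^{m\theta R}v(r)$ in polar coordinates. For $m\neq0$ let $\E_m$ be the set of such maps with finite energy, with the distance given by
\[
\|w\|_{\E}=\|\nabla w\|_{L^2(\R^2)}+\|w\|_{L^\infty(\R^2)} .
\]
A map in $\E_m$ has limits $u(0),u(\infty)\in\{\pm\vk\}$. Its degree is $0$ if they agree and $\pm m$ otherwise. After a reflection of the plane and a rotation of the sphere we may assume, and will, that $m\geq1$ and $u(\infty)=\vk$. The nonconstant $m$-equivariant harmonic maps of finite energy are the solitons
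\[
Q^{\pm}_{\alpha,\lambda}=e^{(m\theta+\alpha)R}(h_1,0,\pm h_3),\qquad
h_1=\frac{2(\lambda r)^m}{(\lambda r)^{2m}+1},\quad h_3=\frac{(\lambda r)^{2m}-1}{(\lambda r)^{2m}+1}.
\]
Each has energy $4\pi m$. We measure the excess energy of a map by
\[
\delta^2=E(u)-4\pi|\deg u|\geq0 .
\]

\subsection{Earlier work}
Most known results assume that $\delta$ is small. For $m\geq3$ the solitons are then asymptotically stable, by work of Gustafson, Kang, Nakanishi and Tsai \cite{GKT1,GKT2,GNT}. For $m=1$ they are unstable \cite{BT}, and there are solutions which blow up in finite time \cite{MRR,P,JXYZ}.

The closest earlier work is that of Bejenaru, Pillai and Tataru \cite{BPT} on $m=2$. For degree two data with $\delta\ll1$ they prove uniform Strichartz and local energy bounds for a gauge field, and global existence. Normalizing $\lambda(0)=1$, they show that the scale of the soliton obeys
\begin{equation}\label{old}
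\la t\ra^{-1/2}\les\lambda(t)\les e^{\la t\ra^{C\delta^2}};
\end{equation}
their proof in fact gives the upper bound $\la t\ra^{C\delta^2}$. They also prove stability in $\dot B^1_{2,1}$, and they expect instability in $\dot H^1$.

Much less is known for large data. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT2} proved scattering for $m=1$ and $E<4\pi$. Gustafson and Koo \cite{GK} proved global existence in the radial case $m=0$, where there are no solitons. For $m\geq3$, Yin \cite{Y} recently constructed global solutions with any number of concentric bubbles, and records soliton resolution as an open problem. The corresponding resolution theorems for equivariant wave maps and for the harmonic map heat flow are due to Jendrej and Lawrie \cite{JL1,JL2}. The heat flow dynamics for $m\geq2$ are classified in \cite{KM,JK}.

\subsection{The results}
By a solution we mean the limit of smooth solutions constructed in Proposition~\ref{p:local}, on its maximal interval $I_{max}=(T_-,T_+)$.

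The gauge field of \cite{BPT} vanishes on $Q^+$ but not on $Q^-$, so it cannot disperse when both orientations are present. We use a different one. Let $\mathbf t$ be the tension field $\Delta u+|\nabla u|^2u$, written as a complex function in the Coulomb frame. The \emph{reduced tension field} is
\[
\chi(r)=r^{-3}\int_0^r\mathbf t(r')\,r'^3\,dr' .
\]
It belongs to $L^2(\R^2)$ for every $u\in\E_m$, and it vanishes exactly on harmonic maps; see Section~\ref{s:chi}. Our first result is an a priori bound for $\chi$.

\begin{theorem}\label{t:disp}
Let $m\geq1$ and $u_0\in\E_m$. On $I_{max}\times\R^2$ we have
\[
\|\chi\|_{L^\infty_tL^2_x}+\|\chi\|_{L^4_{t,x}}+\|r^{-1}\chi\|_{L^2_{t,x}}\leq C(m,E(u_0))\,\delta .
\]
\end{theorem}

No smallness is assumed, and the bound holds even if the solution blows up. It leads to a description of every solution. Below, $a\ll b$ means that $a/b\to0$ as $t\to T_+$.

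\begin{theorem}[Soliton resolution]\label{t:res}
Let $m\geq1$ and $u_0\in\E_m$. There are an integer $J\geq0$, alternating signs $\iota_j$, and functions $\alpha_j(t)$ and $\lambda_1(t)\ll\dots\ll\lambda_J(t)$ such that
\begin{equation}\label{res}
\Big\|u(t)-u^*(t)-\sum_{j=1}^J\big(Q^{\iota_j}_{\alpha_j(t),\lambda_j(t)}-\iota_j\vk\big)\Big\|_{\E}\longrightarrow0\qquad\text{as }t\to T_+ .
\end{equation}
Moreover $E(u_0)=E(u^*)+4\pi mJ$, and the following holds.

a) If $T_+=\infty$, then $u^*(t)=\vk+(e^{it\Delta}U_+,0)$ for an $m$-equivariant $U_+\in\dot H^1(\R^2;\mathbb C)$. If $J\geq1$, then $\iota_1=+$ and $\lambda_1\gg t^{-1/2}$.

b) If $T_+<\infty$, then $u^*\in\E_m$ is independent of $t$, $J\geq1$, $\iota_1\vk=u^*(0)$, and $\lambda_1\gg(T_+-t)^{-1/2}$.
\end{theorem}

\begin{corollary}[Threshold theorem]
If $u_0\in\E_m$ has degree zero and $E(u_0)<8\pi m$, then the solution is global and scatters, that is, $J=0$.
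\end{corollary}

Indeed, $J$ is even in case a). In case b) we would have $J=1$ and $\deg u^*\neq0$, hence $E(u_0)\geq8\pi m$. For $m\geq3$ the two-bubble solutions of \cite{Y} show that the threshold is sharp.

Next we rule out case b) whenever $m\geq2$. By the blow-up results for $m=1$ quoted above, this range is optimal.

\begin{theorem}\label{t:gwp}
If $m\geq2$, then \eqref{SM} is globally well-posed in $\E_m$.
\end{theorem}

Our last result concerns the motion along the soliton family when $m=2$. Part b) improves both sides of \eqref{old}, and part c) confirms the instability expected in \cite{BPT}.

\begin{theorem}\label{t:two}
Let $m=2$.

a) If $J\geq1$ in \eqref{res}, then $\alpha_1,\lambda_1$ can be chosen continuous, and
\[
|\log\lambda_1(t)|+|\alpha_1(t)|=o\Big(\frac{\log t}{\log\log t}\Big)\qquad\text{as }t\to\infty .
\]

b) If $u_0(0)=-\vk$ and $\delta$ is small, there are continuous $\alpha,\lambda$ with $\|u(t)-Q^+_{\alpha(t),\lambda(t)}\|_\E\les\delta$ and
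\[
\Big|\log\frac{\lambda(t)}{\lambda(0)}\Big|+|\alpha(t)-\alpha(0)|\les1+\delta\sqrt L+\frac{\delta^2L}{\log L},\qquad L=\log(20+|t|\lambda(0)^2),
\]
for all $t\in\R$, with universal constants.

c) For every $\lambda_*>0$ there are solutions $u_n$ and times $t_n$ such that $u_n(0)\to Q^+_{0,1}$ and $u_n(t_n)\to Q^+_{0,\lambda_*}$ in $\E_2$.
\end{theorem}

We do not know whether the rate in a) is optimal, and we do not construct a solution with $\lambda_1(t)\to\infty$. The Besov space results of \cite{BPT} are neither used nor reproved.

\section{Notations and conventions}

We work in the variable $s=\log r$, and write $u=e^{m\theta R}v(t,s)$ and $b=v_3$. Then \eqref{SM} reads
\begin{equation}\label{veq}
e^{2s}v_t=v\times(v_{ss}+m^2b\vk),
\end{equation}
and $\|w\|_\E\approx\|w_s\|_{L^2}+\|(w_1,w_2)\|_{L^2}+\|w\|_{L^\infty}$ for profiles $w$. Unless stated otherwise, Lebesgue spaces refer to the measure $ds$ on $\R$, the norm $\|\cdot\|$ is that of $L^2(ds)$, and $\la f,g\ra=\int f\bar g\,ds$. We set $D=-i\partial_s$ and $\Delta_k=e^{-2s}(\partial_s^2-k^2)$. For $a>0$, $K_a=(\partial_s+a)^{-1}$ is convolution with $e^{-as}1_{s>0}$. Note that $e^sK_2=K_1e^s$.

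Implicit constants depend only on $m$ and on an upper bound for the energy. In particular $\delta\les1$.

\section{The plan of the proof}

The starting point is a virial identity. If $\Phi=|\partial_1u|^2-|\partial_2u|^2-2i\,\partial_1u\cdot\partial_2u$ is the Hopf differential, then smooth, decaying equivariant solutions satisfy
\begin{equation}\label{vir0}
-\frac d{dt}\int(x\cdot\nabla u)\cdot u_t\,dx=2\int|u_t|^2dx+\frac12\int|\Phi|^2dx .
\end{equation}
For $m=0$ this is the identity used in \cite{GK}. It keeps its sign for every $m$, and its right side vanishes only on harmonic maps.

The functional in \eqref{vir0} is not controlled by the energy. We therefore truncate it at a high frequency with respect to $s$. The correction is quadratic in $\chi$, so that solitons produce no errors. To estimate the remaining errors we first gain one $s$-derivative of $\chi$, using a bounded function of the dilation generator as a multiplier. Such multipliers were used by Soffer \cite{So} and by Liu and Soffer \cite{LS}. The gain plays the role of the additional regularity of minimal solutions in \cite{KTV,GK}, but no compactness argument is needed. This occupies Sections~\ref{s:lin}--\ref{s:vir}.

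Theorem~\ref{t:disp} implies that $\chi$ has an asymptotic state. In Section~\ref{s:res} this reduces Theorem~\ref{t:res} to an ODE analysis at fixed time.

Sections~\ref{s:mod} and \ref{s:final} follow the outermost soliton. We use the normal form idea of \cite{GNT}, which is also central in \cite{BPT}. There are two new points. Inner solitons must be allowed, and for $m=2$ the normal form correction is not small, so we define it through an ODE in $s$.

\section{The equation in the Coulomb gauge}

\subsection{The frame}
We use the gauge of \cite{CSU} and the two fields of \cite{BIKT2}. Let $e_1$ and $e_2=v\times e_1$ be an orthonormal tangent frame which is parallel in $s$. We normalize it so that $O=(e_1,e_2,v)\in SO(3)$ tends to the identity as $s\to\infty$. Let $p,p_0,\nu$ be the products of $v_s,v_t,\vk$ with $e_1+ie_2$, and set
\[
\tau=p_s+m^2b\nu,\qquad f^\pm=p\pm m\nu,\qquad \cH=\tfrac12(|p|^2-m^2|\nu|^2),\qquad \cJ=\Im(\bar\nu p).
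\]
Thus $\tau=r^2\mathbf t$, and $|\nu|^2+b^2=1$. Direct differentiation gives
\begin{equation}\label{space}
\nu_s=-bp,\quad b_s=\Re(\bar\nu p),\quad \tau=(\partial_s\pm mb)f^\pm,\quad \cH_s=\Re(\bar p\tau),\quad \cJ_s=\Im(\bar\nu\tau).
\end{equation}
Also $\|f^\pm\|^2=E/\pi\pm2m\int b_s\,ds$, so $\min_\pm\|f^\pm\|^2=\delta^2/\pi$.

\begin{lemma}\label{l:frame}
The normalized frame exists and is unique, and $|O(s)-I|\les\|\nu\|_{L^2\cap L^\infty(s,\infty)}$. For two maps we have
\[
\|O-\tilde O\|_{L^\infty}+\|v-\tilde v\|_\E\les\sum_\pm\|f^\pm-\tilde f^\pm\|\les\|v-\tilde v\|_\E .
\]
\end{lemma}

\begin{proof}
We have $O_s=\Omega O=O\Omega'$, where $\Omega$ is the cross product with $v\times v_s$ and $\Omega'$ is a fixed linear function of $p$. With $V=v-b\vk$,
\[
v\times v_s=\partial_s(b\vk\times V)+2b_sV\times\vk+V\times V_s,\qquad p=-\partial_s(b\nu)+b_s\nu+|\nu|^2p .
\]
So both matrices have the form $\partial_sa+c$ with $a\in H^1$ and $c\in L^1$. Integrate $O_s=(\partial_sa+c)O$, and move the derivative from $a$ to $O$, using $O_s\in L^2$. This shows that $O$ has a limit at infinity, and gives the first bound.

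The same integration by parts applies to
\[
\partial_s(\tilde O^TO)=\tilde O^T(\Omega-\tilde\Omega)O,\qquad \partial_s(O\tilde O^T)=O(\Omega'-\tilde\Omega')\tilde O^T .
\]
For $\Omega$, the pair $(a,c)$ is a Lipschitz function of $v$. For $\Omega'$ it is a Lipschitz function of $(p,\nu)\in L^2$, by \eqref{space} and $b(\infty)=1$. Hence either distance controls $\|O-\tilde O\|_{L^\infty}$. The remaining bounds follow, since $p,\nu,-i\nu$ are the components of the $L^2$ fields $v_s,\ \vk-bv,\ \vk\times v$.
\end{proof}

For a smooth, decaying solution let $A=\partial_te_1\cdot e_2$. Equation \eqref{veq} and the frame equations give
\begin{equation}\label{time}
\begin{gathered}
p_0=ie^{-2s}\tau,\qquad p_t=\partial_sp_0-iAp,\qquad \nu_t=-bp_0-iA\nu,\qquad b_t=\Re(\bar\nu p_0),\\
A_s=\Im(p\bar p_0)=-e^{-2s}\cH_s .
\end{gathered}
\end{equation}
Since $A$ vanishes at infinity,
\begin{equation}\label{Adef}
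e^{2s}A=a-\cH,\qquad a(s)=2\int_s^\infty e^{2(s-s')}\cH(s')\,ds' .
\end{equation}

\subsection{Local theory}
Call data \emph{regular} if the profile is smooth and equals a pole near $s=\pm\infty$. Such data are dense in $\E_m$. By \cite{SSB,DW,MG} they have unique smooth local solutions, which persist as long as $\|\nabla u\|_{H^2}$ stays bounded. We call these solutions regular as well.

The covariant derivatives $\xi_n=\nabla^n\partial u$ satisfy
\[
\nabla_t\xi_n=u\times\nabla_j\nabla_j\xi_n+\sum_{n_1+n_2+n_3=n}\xi_{n_1}*\xi_{n_2}*\xi_{n_3}.
\]
The Gagliardo--Nirenberg inequality then gives $\frac d{dt}\|\xi_n\|_{L^2_x}\les_n\|\nabla u\|_{L^\infty}^2\|\xi_n\|_{L^2_x}$. So a regular solution persists as long as $\int\|\nabla u\|_{L^\infty}^2dt<\infty$. The energy estimate with weights $\la x\ra^l$ shows, by induction on $l$, that $\nabla u(t)$ is a Schwartz function. Thus $p,\nu,\tau$ decay faster than any exponential as $s\to\infty$. By equivariance, $p,\nu=O(e^s)$ and $\tau=O(e^{3s})$ as $s\to-\infty$. The same holds for their derivatives. These bounds justify all integrations by parts below.

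\begin{proposition}\label{p:local}
For $u_0\in\E_m$ there are a maximal interval $I_{max}$ and a unique $u\in C(I_{max};\E_m)$ which, on compact subintervals, is the uniform limit of regular solutions whose data tend to $u_0$. It solves \eqref{SM} in distributions, conserves energy, and depends continuously on $u_0$. If $T_+<\infty$, then $u(t)$ has no limit in $\E_m$ as $t\to T_+$.
\end{proposition}

\begin{proof}
Let $\psi^\pm=f^\pm/r$, $b_0=b(-\infty)$, $k_\pm=1\pm mb_0$ and $\Psi^\pm=e^{ik_\pm\theta}\psi^\pm$. For regular solutions, \eqref{time} gives $(\partial_t+iA)f^\pm=(\partial_s\mp mb)p_0$. This is equivalent to
\begin{equation}\label{nls}
(i\partial_t+\Delta)\Psi^\pm=V^\pm\Psi^\pm,\qquad V^\pm=A+r^{-2}\big(\pm2m(b-b_0)-m^2|\nu|^2\mp mb_s\big).
\end{equation}
The origin is removable because $\Psi^\pm\in H^1(\R^2)$. With $B=\Re(\psi^+\overline{\psi^-})$ and $B'=|\psi^+|^2-|\psi^-|^2$ we have
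\[
A=-\frac B2+\int_r^\infty B\,\frac{dr'}{r'},\quad \frac{b_s}{r^2}=\frac{B'}{4m},\quad \frac{b-b_0}{r^2}=\frac1{4m}\int_0^1B'(yr)\,y\,dy,\quad \frac\nu r=\frac{\psi^+-\psi^-}{2m}.
\]
Both integral operators are bounded on $L^2(rdr)$. So \eqref{nls} is a closed cubic system with $\|V^\pm\|_{L^2_x}\les\|\Psi\|_{L^4_x}^2$. The standard Strichartz contraction argument \cite[\S4.7]{C} gives maximal solutions in $C_tL^2_x\cap L^4_{t,x}$, with continuous dependence. The time of existence is uniform on compact subsets of $L^2_x$.

At least one of $k_\pm$ is nonzero, so $|B|/r\les|\Psi||\nabla\Psi|$. Hence $\|\nabla V^\pm\|_{L^2_x}\les\|\Psi\|_{L^4_x}\|\nabla\Psi\|_{L^4_x}$, and $H^1$ regularity persists. For regular data we therefore have $\Psi\in L^4_tW^{1,4}_x\subset L^4_tL^\infty_x$ on compact subintervals. Since $|\nabla u|\approx|\Psi|$, the regular solution exists as long as $\Psi$ does. All assertions now follow by approximation and Lemma~\ref{l:frame}.
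\end{proof}

\subsection{The reduced tension field}\label{s:chi}
For any $u\in\E_m$ we have $\tau\in H^{-1}$. We define
\[
\phi=K_2\tau,\qquad \chi=e^{-s}\phi,\qquad \rho=p-\phi,\qquad \rho^\pm=\rho\pm m\nu=f^\pm-\phi,\qquad P=\rho^+\overline{\rho^-}.
\]
This is the field $\chi$ of the introduction. Up to constants, the three norms in Theorem~\ref{t:disp} are $\sup_t\|\phi\|$, $\ (\int\|\phi\chi\|^2dt)^{1/4}$ and $(\int\|\chi\|^2dt)^{1/2}$.

From \eqref{space} we get $\rho=K_2(2p-m^2b\nu)$ and $\rho^\pm=K_2((2\mp mb)f^\pm)$. Therefore
\begin{equation}\label{basic}
\|\rho\|_{H^1}+\|\nu\|_{H^1}\les1,\qquad \|\phi\|+\min_\pm\|\rho^\pm\|_{H^1}\les\delta,
\end{equation}
\begin{equation}\label{rho}
\rho_s=2\phi-m^2b\nu,\qquad (\partial_s\pm mb)\rho^\pm=(2\mp mb)\phi .
\end{equation}
By \eqref{rho}, $|P_s|\les|\phi|(|\rho|+|\nu|)$. Since $P(\pm\infty)=0$, it follows that
\begin{equation}\label{P}
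|P(s)|\les\min\{\|\phi\|_{L^2(-\infty,s)},\|\phi\|_{L^2(s,\infty)}\},\qquad \|e^{-s}P\|_{L^2\cap L^\infty}\les\|\chi\| .
\end{equation}

\begin{lemma}\label{l:neck}
If $|\nu|\leq\frac12$ on a possibly unbounded interval $\mathcal I=(s_1,s_2)$, then
\[
\|p\|_{L^2(\mathcal I)}+\|\nu\|_{L^2(\mathcal I)}\les\|\nu\|_{L^\infty(\mathcal I)}+\min\{\|\phi\|_{L^2(-\infty,s_2)},\|\phi\|_{L^2(s_1,\infty)}\}^{1/2}.
\]
\end{lemma}

\begin{proof}
On $\mathcal I$ the function $b$ has a fixed sign and $|b|\geq\frac12$. Integrating each equation for $\rho^\pm$ in its stable direction gives $\|\rho^\pm\|_{L^2(\mathcal I)}\les\|\rho^\pm\|_{L^\infty(\mathcal I)}+\|\phi\|_{L^2(\mathcal I)}$. Now use $|\rho^\pm|\leq2m|\nu|+|P|^{1/2}$ and \eqref{P}.
\end{proof}

\section{Estimates for the linear flow}\label{s:lin}

\begin{lemma}\label{l:str}
Let $k\geq1$ be an integer and $(i\partial_t+\Delta_k)\chi=F+r^{-2}G$ on a time interval containing $t_0$. Then
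\[
\|\chi\|_{L^\infty_tL^2(rdr)}+\|r^{1/2}\chi\|_{L^4_tL^\infty}\les\|\chi(t_0)\|_{L^2(rdr)}+\|F\|_{L^{4/3}(rdrdt)}+\|G\|_{L^2(dsdt)} .
\]
\end{lemma}

\begin{proof}
The free flow maps $L^2(rdr)$ into $L^4(rdrdt)$, by the Strichartz estimate in $\R^2$. It maps into $L^2(dsdt)$ by the Hankel transform, Plancherel's theorem in $t$, and $\int_0^\infty J_k(y)^2dy/y<\infty$. Its kernel has modulus $|2t|^{-1}|J_k(rr'/2t)|\les(|t|rr')^{-1/2}$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality then give the $L^4_tL^\infty$ bound. The inhomogeneous estimates follow by duality and the Christ--Kiselev lemma \cite{CK}, since both source exponents in time are less than $4$.
\end{proof}

In the next lemma $\chi$ is smooth and, with its derivatives, is $O(e^{2s})$ at $-\infty$ and $O(e^{-3s})$ at $+\infty$. This is the case for regular solutions.

\begin{lemma}\label{l:mult}
Let $ie^{2s}\chi_t+\chi_{ss}=G$ and $\phi=e^s\chi$. Let $g$ be real on $\R$, and analytic and polynomially bounded in $|\Im\xi|<2$. Put $\beta(\xi)=-\Im g(\xi-i)$. Then
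\begin{equation}\label{mult}
\frac d{dt}\la g(D)\phi,\phi\ra=2\la D^2\beta(D)\chi,\chi\ra+2\Im\la G,g(D-i)\chi\ra .
\end{equation}
Consequently, on any time interval and uniformly in $\Lambda\geq4$,
\begin{equation}\label{gain}
\int\|\min(|D|,\Lambda)\chi\|^2dt\les\Lambda\sup_t\|\phi\|^2+\int\|\chi\|^2+\|G\|^2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The identity follows from $i\phi_t=e^{-s}(D^2\chi+G)$ and $e^{-s}g(D)e^s=g(D-i)$. Now take $g(\xi)=\Lambda\arctan(\xi/\Lambda)$. Then $|g|\les\Lambda$ on $\R$, $\ |g(\xi-i)|\les1+\min(|\xi|,\Lambda)$, and
\[
\beta(\xi)=\int_0^1\Re g'(\xi-iy)\,dy\approx\frac{\Lambda^2}{\Lambda^2+\xi^2}.
\]
Integrate \eqref{mult} in time, and absorb the last term by the Cauchy--Schwarz inequality.
\end{proof}

\section{The structure of the nonlinearity}

In this section and the next, the solution is regular. Define a real-linear symmetric map $S$ of $\mathbb C$, and functions of $(s,z)\in\R\times\mathbb C$, by
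\[
Sz=m^2\big(b^2z-i\nu\Im(\bar\nu z)\big),\qquad \eta(s,z)=\tfrac12|z|^2+\Re(\bar\rho z)+\tfrac12\Re P,
\]
\[
\cN(s,z)=(5+a+S)z-\eta(s,z)(\rho+z).
\]
Note that $\eta(s,\phi)=\cH$. It is important that $\cN$ is a gradient in $z$:
\begin{equation}\label{grad}
\cN=\nabla_z\mathcal P,\qquad \mathcal P(s,z)=\tfrac12\Re\big(\bar z\,(5+a+S)z\big)-\tfrac12\eta(s,z)^2 .
\end{equation}

\begin{lemma}
The reduced tension field solves
\begin{equation}\label{chieq}
ie^{2s}\chi_t+\chi_{ss}=G:=e^{-s}\cN(s,\phi)+K_1G_0,\qquad G_0=(2S-S_s-8)\chi+e^{-s}\cH\rho_s .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{time},
\[
\tau_t=\partial_s^2p_0+m^2\big(\Re(\bar\nu p_0)\nu-b^2p_0\big)-iA_sp-iA\tau .
\]
Apply $ie^sK_2$, and use $K_2(A\tau)=A\phi-K_2(A_s\phi)$. Since $e^sp_0=i(\partial_s+3)\chi$, we obtain
\[
ie^{2s}\chi_t=-K_1(\partial_s-1)^2(\partial_s+3)\chi+K_1S(\partial_s+3)\chi+e^{2s}A\chi+e^sK_2(A_s\rho).
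\]
We treat the four terms in order. The first equals $-\chi_{ss}+5\chi-8K_1\chi$, because $(y-1)^2(y+3)=(y+1)(y^2-5)+8$. The second equals $S\chi+K_1(2S-S_s)\chi$. The third is $(a-\cH)\chi$. The fourth equals $-e^{-s}\cH\rho+K_1(e^{-s}\cH\rho_s)$, because $A_s=-e^{-2s}\cH_s$ and $K_2e^{-2s}\partial_s=e^{-2s}$.
\end{proof}

We measure the solution by
\[
d(t)^2=\|\chi\|^2+\|\phi\chi\|^2,\qquad X(I)=\int_Id^2\,dt,\qquad W(I)=\int_I\|e^{-s/2}\phi\|_{L^\infty}^4\,dt .
\]

\begin{lemma}\label{l:non}
At each time,
\begin{gather}
\|e^{-s}\cH\|\les d\les\|\chi\|+\|e^{-s}\cH\|,\label{coer}\\
\|G+\tfrac12|\phi|^2\chi\|\les d,\qquad \|G\|+\|G_0\|\les d+\|e^{-s/2}\phi\|_{L^\infty}^2 .\label{Gest}
\end{gather}
If $|z|,|z'|,|\phi(s)|\leq\Theta$, then
\begin{equation}\label{Nest}
|\cN(s,z)|+|\partial_s\cN(s,z)|\les\Theta+\Theta^3+|P|,\qquad |\cN(s,z)-\cN(s,z')|\les(1+\Theta^2)|z-z'| .
\end{equation}
\end{lemma}

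\begin{proof}
The functions $\rho,P,S,a$ are bounded. By \eqref{space}, \eqref{Adef} and \eqref{rho},
\[
|\rho_s|+|S_s|\les1+|\phi|,\qquad \|\rho_s\|+\|S_s\|\les1,\qquad |a_s|\les1+|\phi|^2,\qquad |P_s|\les|\phi| .
\]
These bounds give \eqref{Nest}. Since $|\cH-\frac12|\phi|^2|\les|\phi|+|P|$, the bound \eqref{P} gives \eqref{coer}. It also gives
\[
\|e^{-s}\cN(s,\phi)+\tfrac12|\phi|^2\chi\|+\|G_0\|_{L^1+L^2}\les d,\qquad \|G_0\|\les d+\|\phi^2\chi\| .
\]
Finally, $K_1$ maps $L^1+L^2$ into $L^2$, and $\|\phi^2\chi\|\leq\|\phi\|\,\|e^{-s/2}\phi\|_{L^\infty}^2$.
\end{proof}

The next bound is linear in $X$, which is what allows us to dispense with smallness.

\begin{lemma}\label{l:W}
For every compact interval $I$,
\[
W(I)\les\delta^2(\delta^2+X(I)),\qquad \int_I\|G\|^2+\|G_0\|^2\,dt\les\delta^2+X(I).
\]
\end{lemma}

\begin{proof}
We may assume $\delta>0$. Split $I$ into at most $1+X(I)/\delta^2$ intervals on which $X\leq\delta^2$. On each of them, apply Lemma~\ref{l:str} to
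\[
(i\partial_t+\Delta_1)\chi=-\tfrac12|\chi|^2\chi+r^{-2}\big(G+\tfrac12|\phi|^2\chi-\chi\big).
\]
By \eqref{basic} and \eqref{Gest}, the right side of that estimate is $O(\delta+\delta^{3/2})=O(\delta)$. So each interval contributes $O(\delta^4)$ to $W$. The second bound follows from \eqref{Gest}.
\end{proof}

\section{The virial estimate}\label{s:vir}

The following lemma is \eqref{vir0} in the present variables.

\begin{lemma}\label{l:vir}
The quantity $\mathcal V=\int\Im(\bar p\tau)\,ds$ satisfies
\[
\dot{\mathcal V}=2\int e^{-2s}\big(|\tau|^2+\cH^2+m^2\cJ^2\big)\,ds .
\]
\end{lemma}

\begin{proof}
By \eqref{space}, $\mathcal V=\int\Im(\bar pp_s+m^2\bar\nu\nu_s)\,ds$. Hence \eqref{time} gives
\[
\dot{\mathcal V}=\int2\Im(\overline{\partial_sp_0}\,p_s)+2m^2b^2\Im(\bar p_0p)+A\,\partial_s(|p|^2+m^2|\nu|^2)\,ds .
\]
Substitute $p_s=\tau-m^2b\nu$, and integrate by parts using $(b\nu)_s=b_s\nu-b^2p$. The terms with $b^2$ cancel, leaving
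\[
\dot{\mathcal V}=\int2\Im(\overline{\partial_sp_0}\,\tau)+2m^2b_s\Im(\bar p_0\nu)+2e^{-2s}\cH_s(\cH+m^2|\nu|^2)\,ds .
\]
Since $p_0=ie^{-2s}\tau$, the first term contributes $2\int e^{-2s}|\tau|^2$. The others equal $2e^{-2s}(\cH\cH_s+m^2\cJ\cJ_s)$, because
\[
|\nu|^2\Re(\bar p\tau)-\Re(\bar\nu p)\Re(\bar\nu\tau)=\Im(\bar\nu p)\Im(\bar\nu\tau).
\]
One more integration by parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:disp}]
Let the solution be regular, with $\delta>0$. Fix a compact interval $I$ and put $X=X(I)<\infty$. We claim that $X\les\delta^2$. We may assume that $\Lambda=X^{1/2}/\delta$ is large. Then Lemma~\ref{l:W} and \eqref{gain} give
\begin{equation}\label{allX}
W(I)+\int_I\|G_0\|^2+\|\min(|D|,\Lambda)\chi\|^2\,dt\les X .
\end{equation}

\emph{Step 1: the choice of a frequency.} For $N\geq4$ set
\[
\Pi=N^2(N^2+D^2)^{-1},\qquad \phi_1=\Pi\phi,\qquad \phi_2=\phi-\phi_1,\qquad \chi_2=e^{-s}\phi_2 .
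\]
The kernel of $\Pi$ is $\frac N2e^{-N|s|}$. So $\Pi$ and $N^{-1}\partial_s\Pi$ are uniformly bounded on $e^{\gamma s}L^q$ for $0\leq\gamma\leq1$ and $1\leq q\leq\infty$. The function $\chi_2$ is obtained from $\chi$ by a Fourier multiplier of modulus comparable to $(1+\xi^2)/(N^2+\xi^2)$. Summing over dyadic $N$,
\[
\sum_{4\leq N\leq\Lambda}N^2\Big(\frac{1+\xi^2}{N^2+\xi^2}\Big)^2\les1+\min(|\xi|,\Lambda)^2 .
\]
By \eqref{allX} we can therefore fix $N\in[4,\Lambda]$ such that
\begin{equation}\label{pigeon}
N^2\int_I\|\chi_2\|^2dt\les\frac X{\log\Lambda}.
\end{equation}

\emph{Step 2: the truncated functional.} Let $\mathcal F=\mathcal V-\la D(1-\Pi)\phi,\phi\ra$. We have $\tau=\phi_s+2\phi$ and $\int\Im(\bar\nu\tau)=\int\cJ_s=0$. Hence, for either sign,
\[
\mathcal F=\la D\Pi\phi,\phi\ra+\int\Im(\overline{\rho^\pm}\,\tau)\,ds,
\]
and \eqref{basic} gives $|\mathcal F|\les N\delta^2$.

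We differentiate $\mathcal F$ using Lemma~\ref{l:vir} and \eqref{mult}. Note that $\|e^{-s}\tau\|^2=\|\chi_s\|^2+9\|\chi\|^2$. The function $\beta$ associated with $D(1-\Pi)$ is $1-\beta_N$, where
\[
\beta_N(\xi)=\frac{N^2(N^2-1-\xi^2)}{(\xi^2+(N-1)^2)(\xi^2+(N+1)^2)} .
\]
The terms $\|\chi_s\|^2$ cancel. Moreover $\beta_N\geq0$ for $|\xi|\leq N/2$, and $\xi^2|\beta_N|\les N^2$. Thus
\begin{equation}\label{Fdot}
\dot{\mathcal F}\geq18\|\chi\|^2+2\|e^{-s}\cH\|^2-CN^2\|\chi_2\|^2-2\Re\la G,e^{-s}\partial_s\phi_2\ra .
\end{equation}

\emph{Step 3: the last term in \eqref{Fdot}.} The part $K_1G_0$ of $G$ contributes $O(\|G_0\|\|\chi_2\|)$, after an integration by parts. For the local part we write
\[
\cN(\phi)\overline{\partial_s\phi_2}=\big[\cN(\phi)\overline{\partial_s\phi}-\cN(\phi_1)\overline{\partial_s\phi_1}\big]-\big(\cN(\phi)-\cN(\phi_1)\big)\overline{\partial_s\phi_1}.
\]
Let $\Theta=|\phi|+|\phi_1|$ and $\mathcal P'=(\partial_s-2)\mathcal P$, where $z$ is held fixed. By \eqref{grad},
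\[
\Re\int e^{-2s}\big[\cN(\phi)\overline{\partial_s\phi}-\cN(\phi_1)\overline{\partial_s\phi_1}\big]ds=-\int e^{-2s}\big(\mathcal P'(s,\phi)-\mathcal P'(s,\phi_1)\big)ds .
\]
Since $\nabla_z\mathcal P'=(\partial_s-2)\cN$, the bounds \eqref{Nest} and \eqref{P} show that this is at most a multiple of
\[
\|e^{-s}(\Theta+\Theta^3+|P|)\|\,\|\chi_2\|\les\big(\|\chi\|+\|e^{-s/2}\phi\|_{L^\infty}^2\big)\|\chi_2\| .
\]
Again by \eqref{Nest}, the remaining term contributes at most a multiple of
\[
\|\chi_2\|\big(\|e^{-s}\partial_s\phi_1\|+\|e^{-s/2}\Theta\|_{L^\infty}^2\|\partial_s\phi_1\|\big)\les N\|\chi_2\|\big(\|\chi\|+\|e^{-s/2}\phi\|_{L^\infty}^2\big).
\]
By \eqref{allX} and \eqref{pigeon}, the time integral of the last term in \eqref{Fdot} is $O(X/\sqrt{\log\Lambda})$.

\emph{Step 4: conclusion.} Integrate \eqref{Fdot} and use \eqref{coer}. This gives
\[
X\les N\delta^2+\frac X{\sqrt{\log\Lambda}}\leq X\Big(\frac1\Lambda+\frac1{\sqrt{\log\Lambda}}\Big).
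\]
So $\Lambda\les1$, which is the claim. Lemma~\ref{l:W} now gives $W\les\delta^4$ and $\|G\|_{L^2(dsdt)}\les\delta$. Finally,
\[
\int_I\|\phi\chi\|^2dt\leq\sup_t\|\phi\|\;W^{1/2}X^{1/2}\les\delta^4 .
\]

For general data, $\phi\in L^2$ depends continuously on $u$, so the bounds pass to the limit. Taking weak limits, we also find that every solution satisfies
\begin{equation}\label{scat}
(i\partial_t+\Delta_{m+1})\chi=r^{-2}\tilde G,\qquad \tilde G\in L^2(I_{max}\times\R,\,dsdt),
\end{equation}
in the Duhamel sense.
\end{proof}

\section{The resolution into solitons}\label{s:res}

We prove Theorem~\ref{t:res}. Let $s(t)=\frac12\log t$ if $T_+=\infty$, and $s(t)=\frac12\log(T_+-t)$ otherwise. All limits are taken as $t\to T_+$.

\emph{Step 1: the asymptotic state of $\chi$.} By \eqref{scat} and Lemma~\ref{l:str}, $e^{-it\Delta_{m+1}}\chi(t)$ converges in $L^2(rdr)$. If $T_+<\infty$, this means that $\phi(t)$ converges in $L^2$.

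If $T_+=\infty$, let $\chi_L$ be the limiting free wave, and put $U=(\partial_s-m)^{-1}(e^s\chi_L)\in H^1$. The operator $\partial_r-m/r$ intertwines $\Delta_m$ and $\Delta_{m+1}$. So $e^{im\theta}U=e^{it\Delta}U_+$ for some $U_+\in\dot H^1$. For Schwartz data, the dispersive estimate and mass conservation give
\[
\|U(t)\|_{L^2\cap L^\infty}+\|U_s(t)\|_{L^2(-\infty,s(t))}\to0 .
\]
By density this holds in general. In particular $\|\phi-U_s\|\to0$. In both cases we have
\begin{equation}\label{in1}
\|\phi(t)\|_{L^2(-\infty,s(t))}\to0 .
\end{equation}

\emph{Step 2: the region beyond the self-similar scale.} The components of $v_t$ are $ie^{-2s}(\phi_s+2\phi)$, and the frame is bounded in $H^1_{loc}$. So on a unit interval around any $s_0$,
\[
\|v(t_2)-v(t_1)\|_{H^{-1}}\les e^{-s_0}\int_{t_1}^{t_2}\|\chi\|\,dt .
\]
Interpolating with the energy bound, we obtain
\[
|v(t_2,s)-v(t_1,s)|^4\les e^{-s}|t_2-t_1|^{1/2}\Big(\int_{t_1}^{T_+}\|\chi\|^2dt\Big)^{1/2},\qquad t_1<t_2 .
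\]
If $T_+=\infty$, put $v^*=\vk$, let $t_2\to\infty$, and then let $t_1\to\infty$. If $T_+<\infty$, let $t_2\to T_+$; this defines a limit profile $v^*$, which has finite energy and satisfies $v^*(\infty)=\vk$. In both cases,
\begin{equation}\label{in2}
\sup_{s\geq s(t)-Z}|v(t,s)-v^*(s)|\to0\qquad\text{for every }Z .
\end{equation}

\emph{Step 3: the region $s\leq s(t)$.} Fix a sequence $t_n\to T_+$. By \eqref{in1} and \eqref{P}, $P\to0$ uniformly in this region. Suppose that $s_n\leq s(t_n)$ and $|\nu(t_n,s_n)|\geq c>0$. Then $s(t_n)-s_n\to\infty$ by \eqref{in2}. Along a subsequence, $\rho^\pm(t_n,s_n)\to0$ for one choice of sign. By \eqref{rho}, $f^\pm(t_n,s_n+\cdot)\to0$ in $L^2_{loc}$. Hence $v(t_n,s_n+\cdot)$ has a subsequence which converges in $H^1_{loc}$ to a nonconstant solution of $v_s=\mp m(\vk-bv)$. Such a solution is a soliton.

Each soliton has energy $4\pi m$. We can therefore select a maximal finite family of such sequences $s^1_n>\dots>s^J_n$ with diverging mutual distances. By maximality, $\nu$ is uniformly small at distance more than $Z$ from these points, provided $Z$ and then $n$ are large. On each of the remaining intervals, $v$ stays near one pole, and its energy is small by Lemma~\ref{l:neck} and \eqref{in1}. Thus the orientations alternate, and on $s\leq s(t_n)$ the profile is a superposition of $J$ solitons, up to an error which tends to zero in $\E$.

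\emph{Step 4: the region $s\geq s(t)$.} Suppose first that $T_+<\infty$. By Lemma~\ref{l:neck}, \eqref{in2} and the convergence of $\phi$, the energy in $[s(t),-Z]\cup[Z,\infty)$ is small when $Z$ is large and $t$ is close to $T_+$. On $[-Z,Z]$, the field $p=\rho+\phi$ is precompact in $L^2$ and the frame is precompact in $L^\infty$. So $v(t)\to v^*$ in $H^1(-Z,Z)$. Hence $v(t)-v^*\to0$ in $\E$ on $s\geq s(t)$.

Suppose now that $T_+=\infty$. By \eqref{rho} and Step 1, the functions $\tilde\rho^\pm=\rho^\pm-(2\mp mb)U$ satisfy
\[
\|(\partial_s\pm mb)\tilde\rho^\pm\|\les\|\phi-U_s\|+\|U\|_{L^2\cap L^\infty}\to0 .
\]
For $s\geq s(t)$ we have $b\geq\frac12$. Also $\tilde\rho^-(\infty)=0$, and $\tilde\rho^+(s(t))\to0$ by \eqref{P}, \eqref{in1} and \eqref{in2}. Therefore $\rho^\pm$, and so $\rho$ and $\nu$, tend to zero in $L^2(s(t),\infty)$. Lemma~\ref{l:frame} shows that $O\to I$ uniformly there. Since $p=\rho+\phi$, we conclude that $v-\vk-(U,0)\to0$ in $\E$ on $s\geq s(t)$.

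\emph{Step 5: conclusion.} The solitons have vanishing energy in $s\geq s(t)$, and the profile of $u^*$ has vanishing energy in $s\leq s(t)$. So every sequence $t_n\to T_+$ has a subsequence along which \eqref{res}, the separation of scales and the energy identity hold. The energy identity shows that $J$ does not depend on the subsequence, and $u^*$ determines the signs. Hence the infimum, over all parameters, of the error in \eqref{res} plus the ratios of consecutive scales tends to zero as $t\to T_+$. Choosing near minimizers gives $\alpha_j(t)$ and $\lambda_j(t)$. Finally, $T_+<\infty$ and $J=0$ would contradict Proposition~\ref{p:local}. \qed

\section{The dynamics of the outermost soliton}\label{s:mod}

From now on $m\geq2$. The normalization $v(\infty)=\vk$ is not used in this section.

\subsection{The modulation parameters}
Write $\ell=e^\sigma=\lambda^{-1}$ and $\mu=m\sigma+i\alpha$, and let $Q=Q_\mu$ be the profile of $Q^+_{\alpha,\lambda}$. Then $h_1=\sech m(s-\sigma)$ and $h_3=\tanh m(s-\sigma)$. Let $\bF=F_1+iF_2$, where
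\[
F_1=(h_3\cos\alpha,h_3\sin\alpha,-h_1),\qquad F_2=(-\sin\alpha,\cos\alpha,0).
\]
Dot products are bilinear. We have
\begin{equation}\label{Qid}
Q_s=m(\vk-h_3Q)=-mh_1F_1,\qquad \bF_s=mh_1Q,\qquad Q_t\cdot\bF=h_1\dot\mu .
\end{equation}
Set $\ve=v-Q$ and $\ff=v_s-m(\vk-bv)$. The tangent vector $\ff$ has component $f^-$.

Fix a bump function $\varphi_0\geq0$ supported in $[-1,1]$, and a small $\eta_0=\eta_0(m)$. Let $s_0\leq\infty$. We assume that on a time interval there is a continuous $\mu(t)$ such that
\begin{equation}\label{M}
\|\ve\|_{L^\infty(\sigma-1/\eta_0,\,s_0)}<\eta_0,\qquad \sigma<s_0-2,\qquad \int v\cdot\bF\,\varphi_0(s-\sigma)\,ds=0 .
\end{equation}
The last condition is standard. By \eqref{Qid}, its differential in $\mu$ at $v=Q$ is $-(\int h_1\varphi_0)\,d\mu$. So, whenever $v$ is uniformly close to some $Q_{\mu'}$ near its center, the implicit function theorem gives a unique nearby $\mu$, which depends smoothly on $v\in L^\infty$.

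Let $\omega=e^{-|s-\sigma|}$. Let $\mathcal S=(-\infty,s_0)$ if $m=2$, and $\mathcal S=(\sigma-1,s_0)$ if $m\geq3$. Define
\[
\cD=\ell^{-1}\big\|\omega(|\ve|+|\ff|)\big\|_{L^2(\mathcal S)} .
\]
When $m=2$, the region $\mathcal S$ contains any inner solitons.

\begin{lemma}\label{l:D}
If \eqref{M} holds, then $\cD\les\|\chi\|+e^{-s_0}$.
\end{lemma}

\begin{proof}
By scaling let $\sigma=0$. Put $d_0=\|\chi\|+e^{-s_0}$. Since $\cD\les1$, we may assume that $d_0$ is small.

\emph{From $\ff$ to $\ve$.} By \eqref{Qid}, $\ve_s=\ff-mh_3\ve-m\ve_3v$. Since $v\cdot\ve=\frac12|\ve|^2$, this gives
\begin{equation}\label{epsode}
\big|\partial_s|\ve|+\tfrac m2(h_3+b)|\ve|\big|\leq|\ff| .
\end{equation}
Now $|b|\leq1$, and $1-|h_3|$ is integrable. So $|\ve(s)|\les|\ve(0)|+|\int_0^s|\ff|\,ds'|$ for all $s$. On $[-1,1]$, the function $z=v\cdot\bF$ satisfies $|z|\approx|\ve|$ and $|(z/h_1)_s|\les|\ff|+|\ve|^2$. The orthogonality condition then gives $|\ve(0)|\les\|\ff\|_{L^1(-1,1)}$. It therefore suffices to bound $\omega\ff$. Since $f^-=\rho^-+\phi$ and $\|\omega\phi\|\leq d_0$, it suffices to bound $\omega\rho^-$.

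\emph{The outer region.} For $-1\leq s\leq s'\leq s_0$ we have $m\int_s^{s'}b\geq\frac32(s'-s)-C$. Integrating \eqref{rho} inward from $s_0$, we get
\[
|\rho^-(s)|\les e^{-\frac32(s_0-s)}+\int_s^{s_0}e^{-\frac32(s'-s)}|\phi(s')|\,ds' .
\]
Hence $\|e^{-s}\rho^-\|_{L^2(-1,s_0)}+|\rho^-(0)|\les d_0$. This settles the case $m\geq3$.

\emph{The inner region, $m=2$.} Let $s_*$ be the largest $s<0$ with $|\rho^-(s)|=\eta_0$, and let $s_*=-\infty$ if there is none. We claim that $e^{s_*}\les d_0$. If $s_*$ is finite, then \eqref{P} gives $|\rho^+(s_*)|\les d_0e^{s_*}$. On the other hand $|\rho^+(0)|=|\rho^-(0)+4\nu(0)|\geq1$. Integrating \eqref{rho} from $s_*$ to $0$, and using only $|b|\leq1$, we obtain
\[
1\les e^{-2s_*}|\rho^+(s_*)|+\int_{s_*}^0e^{-2s}|\phi|\,ds\les d_0e^{-s_*}.
\]
This proves the claim, and gives $\|e^s\rho^-\|_{L^2(-\infty,s_*)}\les d_0$.

On intervals of length at most one in $[s_*,0]$, the $L^1$ norm of $\ff$ is at most $\eta_0+d_0$. Starting from $s=-1$ and moving left, \eqref{epsode} and a continuity argument give $|\ve|\leq\frac15$ on $[s_*,-1]$. So $b\leq-\frac34$ there. Integrating \eqref{rho} outward, we get for $s_*<s<0$
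\[
|\rho^-(s)|\les e^{-\frac32(s-s_*)}+\int_{s_*}^se^{-\frac32(s-s')}|\phi(s')|\,ds' .
\]
Thus $\|e^s\rho^-\|_{L^2(s_*,0)}\les e^{s_*}+d_0\les d_0$.
\end{proof}

The bounds in the rest of this section are expressed in terms of $\cD$. The quantities in them depend continuously on $v$, and the inequalities in \eqref{M} are open conditions. So it is enough to prove these bounds for regular solutions.

Equation \eqref{veq} can be written as $e^{2s}v_t=\partial_s(v\times\ff)-m\vk\times\ff$. Therefore, for any vector field $\Xi$,
\begin{equation}\label{test}
e^{2s}v_t\cdot\Xi=\partial_s\big[(v\times\ff)\cdot\Xi\big]+\ff\cdot(v\times\Xi_s+m\vk\times\Xi).
\end{equation}
Differentiate the orthogonality condition in time, and use \eqref{test} with $\Xi=e^{-2s}\varphi_0(s-\sigma)\bF$. This gives
\begin{equation}\label{mudot}
|\dot\mu|\les\ell^{-1}\cD .
\end{equation}
This bound is only square integrable in time, so $\mu$ has to be corrected.

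\subsection{The case $m\geq3$}
Here we test the equation against a constant vector in the inner region. The inner solitons then produce no error.

\begin{proposition}\label{p:three}
Let $m\geq3$ and $s_0<\infty$, and assume \eqref{M} on a compact interval $I$. Then
\[
\osc_I\sigma\les1+\int_I\sqrt{s_0-\sigma}\;\cD^2+e^{-s_0}\cD\,dt .
\]
\end{proposition}

\begin{proof}
Let $\vartheta$ be a smooth function which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put
\[
\varphi(s)=\vartheta(s_0-s),\qquad \Xi=-\vk+\vartheta(s-\sigma)h_3Q .
\]
Thus $\Xi=-\vk$ for $s\leq\sigma$, and $\Xi=h_1F_1$ for $s\geq\sigma+1$. Define $\kappa$ by $\int h_1^2e^{2s}ds=\kappa\ell^2$, and set
\[
\mathcal M=\tfrac{m\kappa}2\ell^2+\int\varphi\,\ve\cdot\Xi\,e^{2s}ds .
\]
Since $|\Xi|e^{2s}\les\ell^2\omega$, assumption \eqref{M} gives $\mathcal M\approx\ell^2$. By \eqref{Qid},
\[
Q_t\cdot\Xi=m\dot\sigma h_1^2,\qquad Q\times\Xi_s+m\vk\times\Xi=0 .
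\]
So \eqref{test} yields
\[
\dot{\mathcal M}=m\dot\sigma\int(1-\varphi)h_1^2e^{2s}ds-\int\varphi_s(v\times\ff)\cdot\Xi\,ds+\int\varphi\,\ff\cdot(\ve\times\Xi_s)\,ds+\int\varphi\,\ve\cdot\Xi_t\,e^{2s}ds .
\]
Both $\Xi_s$ and $\Xi_t$ vanish for $s\leq\sigma$. For $s\geq\sigma$ we have $|\Xi|+|\Xi_s|\les\omega^3$ and $|\Xi_t|\les|\dot\mu|\omega^3$. By \eqref{mudot}, the first two terms are $O(\ell^2e^{-s_0}\cD)$, and the third is $O(\ell^2\cD^2)$. The fourth is at most a multiple of
\[
\ell\,\cD\int_\sigma^{s_0}\omega|\ve|\,ds\les\ell^2\sqrt{s_0-\sigma}\;\cD^2 .
\]
Divide by $\mathcal M$ and integrate in time.
\end{proof}

\subsection{The case $m=2$}
Let $\kappa=\int(1+h_3)h_1\,ds=\pi/2$, and set
\[
\Upsilon=\kappa^{-1}\ell^{-2}e^{2s}e^{i\alpha}h_1\bF=\kappa^{-1}(1+h_3)e^{i\alpha}\bF,\qquad \sU=v\cdot\Upsilon=\ve\cdot\Upsilon .
\]
For $s\geq\sigma$ the vector $\Upsilon$ is constant up to an error $O(h_1)$, and likewise for its derivatives in $\mu$. Thus
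\[
|\Upsilon|+|\Upsilon_s|\les\min(1,e^{4(s-\sigma)}),\qquad |\Upsilon_t|\les h_1|\dot\mu| .
\]
For $\Xi=h_1\bF$, \eqref{Qid} gives $Q\times\Xi_s+2\vk\times\Xi=-2ih_1^2Q$. Since $\ff\cdot Q=-\ff\cdot\ve$, the last term in \eqref{test} is $O(h_1|\ff||\ve|)$. Also $Q\cdot\Upsilon_t=-\kappa^{-1}(1+h_3)h_1e^{i\alpha}\dot\mu$. We obtain the balance law
\begin{equation}\label{bal}
\sU_t=\Gamma_s+\cR,\qquad \Gamma=e^{-2s}(v\times\ff)\cdot\Upsilon+\frac{e^{i\alpha}\dot\mu}\kappa\int_s^\infty(1+h_3)h_1\,ds',
\end{equation}
where $|\cR|\les h_1|\ve|(\ell^{-2}|\ff|+|\dot\mu|)$. Note that $\Gamma(-\infty)=e^{i\alpha}\dot\mu$. Now use $h_1\approx\omega^2$, $\ |\ve_s|\les|\ve|+|\ff|$ and \eqref{mudot}. With norms taken on $(-\infty,s_0)$, we get
\begin{equation}\label{UGR}
\|e^{-s}\sU\|_{H^1}+\|e^s\Gamma\|_{L^2}\les\cD,\qquad \|\cR\|_{L^1}\les\cD^2,\qquad |\sU|\les\min(1,e^{4(s-\sigma)}).
\end{equation}

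We define a corrected parameter $\hat\mu(t,s)$, with imaginary part $\hat\alpha$, by
\begin{equation}\label{ode}
\hat\mu_s=e^{-i\hat\alpha}\,\sU,\qquad \hat\mu(t,-\infty)=\mu(t).
\end{equation}
Let $I$ be a compact interval on which \eqref{M} holds, and assume that $s_1=\frac12\log|I|\leq s_0-1$. Set
\[
X_I=\int_I\cD^2dt,\quad L_I=\log\big(20+|I|\max_I\lambda^2\big),\quad M(t)=\int_{-\infty}^{s_1}|\sU|\,ds,\quad \mu_I(t)=\int_{s_1-1}^{s_1}\hat\mu\,ds .
\]

\begin{lemma}\label{l:hat}
For $t\in I$ we have $|\mu_I(t)-\mu(t)|\leq M(t)$, and
\[
M(t)\les\min\big\{1+\sqrt{L_IX_I},\ |I|^{1/2}\cD(t)\big\},\qquad \osc_I\mu_I\les e^{\sup_IM}X_I+X_I^{1/2}.
\]
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{ode}. The bound $M\les e^{s_1}\cD$ follows from \eqref{UGR}.

Let $\varphi$ equal $1$ for $s\leq s_1$ and $0$ for $s\geq s_1+1$. By \eqref{bal} and \eqref{UGR},
\[
\Big|\frac d{dt}\int\varphi|\sU|^2ds\Big|\les\cD^2,\qquad \int\varphi|\sU|^2ds\les|I|\cD^2 .
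\]
The second bound shows that the time average of $\int\varphi|\sU|^2ds$ over $I$ is $O(X_I)$. The first then shows that its supremum is $O(X_I)$. The region $s<\sigma$ contributes $O(1)$ to $M$, and $s_1-\sigma\leq L_I$. So $M\les1+\sqrt{L_IX_I}$.

Finally let $y=\hat\mu_t-e^{-i\hat\alpha}\Gamma$, which vanishes at $s=-\infty$. By \eqref{bal} and \eqref{ode},
\[
y_s=e^{-i\hat\alpha}\big(\cR-i\hat\alpha_t\sU+i\hat\alpha_s\Gamma\big),\qquad\text{so that}\qquad |y_s|\leq|\sU||y|+|\cR|+2|\sU||\Gamma| .
\]
Gronwall's inequality and \eqref{UGR} give $|y|\les e^{M(t)}\cD^2$ for $s\leq s_1$. Hence $|\dot\mu_I|\les e^M\cD^2+|I|^{-1/2}\cD$, and we integrate over $I$.
\end{proof}

\begin{proposition}\label{p:two}
Let $I$ be as above, with $X_I\les1$. For $t_0\in I$ put $L=\log(20+|I|\lambda(t_0)^2)$. Then $L_I\approx L$, and
\begin{equation}\label{osc}
\osc_I\mu\les1+\sqrt{X_IL}+\frac{X_IL}{\log L}.
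\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma=c(\log L_I)^2/L_I$, with $c$ small. Consider a subinterval $I'$ with $X_{I'}\leq\gamma$. On it, Lemma~\ref{l:hat} gives $e^MX_{I'}\les L_I^{C\sqrt c}\gamma\les1$. Hence $\osc_{I'}\mu\les1+\sqrt{X_{I'}L_I}$.

If $X_I\leq\gamma$, we take $I'=I$. Otherwise we split $I$ into at most $2X_I/\gamma$ such intervals, each of which contributes $O(\log L_I)$. This proves \eqref{osc} with $L_I$ in place of $L$. Consequently
\[
L\leq L_I\leq L+2\osc_I\sigma\leq L+C\Big(1+\sqrt{L_I}+\frac{L_I}{\log L_I}\Big),
\]
and so $L_I\approx L$.
\end{proof}

\section{The conclusion of the proofs}\label{s:final}

\subsection{Proof of Theorem~\ref{t:gwp}}
By time reversal it suffices to show that $T_+=\infty$. Suppose not. By Theorem~\ref{t:res}, $J\geq1$ and $\lambda_1\to\infty$. The rotation $(v_1,v_2,v_3)\mapsto(v_1,-v_2,-v_3)$ preserves \eqref{veq}, so we may assume that $\iota_1=+$.

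Choose $s_0$ such that $|v^*-\vk|<\eta_0/2$ for $s\leq s_0$. By \eqref{res}, condition \eqref{M} holds on some interval $[t_0,T_+)$, with $\sigma=-\log\lambda_1+o(1)\to-\infty$. We may assume that $T_+-t_0\leq e^{2s_0-2}$. Lemma~\ref{l:D} and Theorem~\ref{t:disp} give $\int_{t_0}^{T_+}\cD^2dt\les1$.

If $m=2$, Proposition~\ref{p:two} shows that $\sigma$ is bounded. If $m\geq3$, Proposition~\ref{p:three} shows that $Z(t)=\max_{[t_0,t]}(s_0-\sigma)$ satisfies $Z(t)\leq Z(t_0)+C(1+\sqrt{Z(t)})$, so again $\sigma$ is bounded. This is a contradiction. \qed

\subsection{Proof of Theorem~\ref{t:two}}
a) By \eqref{res} and $\|U(t)\|_{L^\infty}\to0$, condition \eqref{M} holds with $s_0=\infty$ for all large $t$. We may use its parameters as $\alpha_1,\lambda_1$. Apply Proposition~\ref{p:two} on $[t_0,t]$, together with Lemma~\ref{l:D}. This gives
\[
\limsup_{t\to\infty}\frac{\log\log t}{\log t}\,|\mu(t)|\les\int_{t_0}^\infty\|\chi\|^2dt .
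\]
By Theorem~\ref{t:disp}, the right side tends to zero as $t_0\to\infty$.

b) Orbital stability (\cite{GKT1}, \cite[\S4]{GNT}) states that, for small $\delta$, a map in this class is within $O(\delta)$ of some $Q^+_{\alpha,\lambda}$ in the norm of $\E$. So \eqref{M} holds for all $t$, with $s_0=\infty$ and $\|\ve\|_\E\les\delta$. Lemma~\ref{l:D} and Theorem~\ref{t:disp} give $X_I\les\delta^2$. The assertion is now \eqref{osc}.

c) Let $\gamma\in C_c^\infty(1,2)$ be real, and put $\gamma_n(s)=n^{-1}\gamma(s/n)$. With $Q$ and $F_1$ taken at $\mu=0$, consider the data
\[
v_n(0)=Q\cos\gamma_n+F_1\sin\gamma_n .
\]
Then $\delta_n^2+\|v_n(0)-Q\|_\E^2\les\|\gamma_n\|_{H^1}^2\les1/n$, and $\mu(0)=0$. Take $I=[0,e^{6n}]$, so that $s_1=3n$. At $t=0$, the function $\sU=\kappa^{-1}(1+h_3)\sin\gamma_n$ is real and supported in $(n,2n)$. So $\hat\alpha(0,\cdot)=0$, and
\[
\mu_I(0)=\int\sU(0,s)\,ds\longrightarrow\frac4\pi\int\gamma\,ds .
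\]
We have $X_I\les1/n$ and $L_I\approx n$. Lemma~\ref{l:hat} gives $\sup_IM\les1$, and then $\osc_I\mu_I\les n^{-1/2}$. Choose $t_n\in I$ with $\cD(t_n)^2\leq X_I/|I|$. The same lemma gives $|\mu(t_n)-\mu_I(t_n)|\les n^{-1/2}$. Therefore $\mu(t_n)\to\frac4\pi\int\gamma$, and we choose $\gamma$ so that this limit is $-2\log\lambda_*$. Since $\|\ve(t_n)\|_\E\les\delta_n\to0$, the proof is complete. \qed

\end{document}
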